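# Sharp Korn constants for incompatible tensor fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest coefficient of $\|\operatorname{sym}P\|_p$ in the Korn–Maxwell–Sobolev inequality
$$\|P\|_p\le K\|\operatorname{sym}P\|_p+C\|\operatorname{Curl}P\|_r$$
for compactly supported matrix fields, in every dimension and for all admissible exponents. We do the same with $\operatorname{skew}P$ on the left. There the answer is $\max\{p-1,1/(p-1)\}$, with one exception, and for gradients this proves a conjecture of Cassese. For $r=p$ the constant $C$ is explicit and dimension-free on every open set of finite measure. The exception is the planar inequality with $p=2$, $r=1$, for which we find both optimal coefficients.

## 1. Introduction

Let $N\ge2$ and let $\Omega\subset\mathbb R^N$ be open and nonempty. Matrices carry the Frobenius norm, and $\operatorname{dev}X=X-\frac1N(\operatorname{tr}X)I$. For $P:\Omega\to\mathbb R^{N\times N}$, the row-wise curl $F=\operatorname{Curl}P$ and its norm are
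$$F_{ijk}=\partial_jP_{ik}-\partial_kP_{ij},\qquad |F|^2=\sum_i\sum_{j<k}F_{ijk}^2 .$$
For $1<p<\infty$ put
$$\kappa_p=\max\Big\{p-1,\frac1{p-1}\Big\}.$$

### Previous results

Neff, Pauly and Witsch [18] proved
$$\|P\|_2\le\max\{2,\sqrt5\,c_m\}\big(\|\operatorname{sym}P\|_2^2+\|\operatorname{Curl}P\|_2^2\big)^{1/2}$$
for fields with vanishing tangential trace on a bounded domain with connected Lipschitz boundary. Here $c_m$ is the Maxwell constant of the domain.

Lewintan and Neff [16] extended the inequality to $L^p$. Scale-invariant versions, including those with $\operatorname{Curl}P\in L^1$, are due to Garroni, Leoni and Ponsiglione [10], Conti and Garroni [8], and Gmeineder and Spector [13]. Gmeineder, Lewintan and Neff [11] treated the critical and subcritical exponents in all dimensions and classified the maps that can replace $\operatorname{sym}$. Operators other than $\operatorname{Curl}$ are treated in [12]. These works establish when the inequalities hold, but do not determine optimal constants.

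For $p\ne2$ and $N\ge3$, the optimal constant was, to my knowledge, unknown even for gradients. Cassese [7] showed that the best constants in
$$\|\operatorname{skew}\nabla u\|_p\le k\|\operatorname{sym}\nabla u\|_p,\qquad
\|\nabla u-\operatorname{dev}\operatorname{sym}\nabla u\|_p\le k\|\operatorname{dev}\operatorname{sym}\nabla u\|_p$$
lie between $\kappa_p$ and $\sqrt3\,\kappa_p$. He conjectured that they equal $\kappa_p$. For $N=2$ this follows from the recent proof of Iwaniec's conjecture on the Beurling–Ahlfors transform [1].

### New results

For $p\ge2$ put $K_p=\sqrt{1+(p-1)^2}$. For $1<p<2$ define $K_p$ by
$$K_p^p=\max_{0\le t\le1-1/p}\ \frac{\big(t^2+(1-t)^2\big)^{p/2}+p-1-pt}{t^p+p-1-pt}.\tag{1.1}$$
Let $\omega_N$ be the volume of the unit ball, and let $R_\Omega=(|\Omega|/\omega_N)^{1/N}$.

**Theorem 1.** *Let $1<p<\infty$ and $1\le r<\infty$ satisfy*
$$\sigma:=\frac1N+\frac1p-\frac1r\ge0,\qquad (N,p,r)\ne(2,2,1).$$
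*If $\sigma>0$, assume $|\Omega|<\infty$. If $\sigma=0$, read $|\Omega|^\sigma$ as $1$.*

*(a) There is $C=C(N,p,r)$ such that, for all $P\in C_c^\infty(\Omega;\mathbb R^{N\times N})$,*
$$\|P-\operatorname{dev}\operatorname{sym}P\|_p\le\kappa_p\|\operatorname{dev}\operatorname{sym}P\|_p+C|\Omega|^\sigma\|\operatorname{Curl}P\|_r,\tag{1.2}$$
$$\|P\|_p\le K_p\|\operatorname{dev}\operatorname{sym}P\|_p+C|\Omega|^\sigma\|\operatorname{Curl}P\|_r.\tag{1.3}$$
*For $r=p$, the coefficient $C|\Omega|^\sigma$ can be taken to be $\sqrt2\,R_\Omega$.*

*(b) The constants $\kappa_p$ and $K_p$ are optimal on every $\Omega$, even in the weaker inequalities*
$$\|\operatorname{skew}P\|_p\le k\|\operatorname{sym}P\|_p+C'\|\operatorname{Curl}P\|_r,\qquad
\|P\|_p\le K\|\operatorname{sym}P\|_p+C'\|\operatorname{Curl}P\|_r .$$
*That is, for any finite $C'$, the first forces $k\ge\kappa_p$ and the second forces $K\ge K_p$.*

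Scaling a skew-symmetric field shows that $\sigma\ge0$ is necessary. In the one remaining case the optimal constants are strictly larger than $\kappa_2=1$ and $K_2=\sqrt2$.

**Theorem 2.** *Let $N=2$. For all $P\in C_c^\infty(\Omega;\mathbb R^{2\times2})$,*
$$\|\operatorname{skew}P\|_2\le\sqrt3\,\|\operatorname{sym}P\|_2+\frac1{\sqrt{2\pi}}\|\operatorname{Curl}P\|_1,\tag{1.4}$$
$$\|P\|_2\le2\,\|\operatorname{sym}P\|_2+\frac1{\sqrt{2\pi}}\|\operatorname{Curl}P\|_1.\tag{1.5}$$
*In each inequality, and on every $\Omega$, neither coefficient can be decreased, however much the other is increased.*

In Theorem 2 one cannot replace $\operatorname{sym}$ by $\operatorname{dev}\operatorname{sym}$, whatever the constants [11, Example 2.2].

All these estimates pass to the closure of $C_c^\infty$ in the norm $\|P\|_p+\|\operatorname{Curl}P\|_r$. For $p=r=2$ this closure is the space used in [18], and the main estimate of that paper becomes
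$$\|P\|_2\le\sqrt2\,\big(\|\operatorname{dev}\operatorname{sym}P\|_2+R_\Omega\|\operatorname{Curl}P\|_2\big)$$
on every open set of finite measure. Taking $P=\nabla u$ in (1.2) proves Cassese's conjecture for both of his inequalities in all dimensions. Taking $P=\nabla u$ in (1.3) gives the optimal constant in Korn's first inequality, $\|\nabla u\|_p\le K_p\|\operatorname{sym}\nabla u\|_p$.

The lower bound $k\ge\kappa_p$ is already in [7]. The coefficient of $\operatorname{Curl}P$ in Theorem 1 is not claimed to be optimal.

The main step is the following multiplier theorem.

**Theorem 3.** *Let $V,W$ be finite-dimensional Euclidean spaces. Let $m(\xi)=\sum_{j,k}\xi_j\xi_kM_{jk}$, with linear maps $M_{jk}:V\to W$, satisfy*
$$|m(\xi)v|\le|\xi|^2|v|\qquad(\xi\in\mathbb R^N,\ v\in V).$$
*Let $T$ be the Fourier multiplier with symbol $m(\xi)/|\xi|^2$. Then, for $1<p<\infty$ and $f\in L^p(\mathbb R^N;V)$,*
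$$\|Tf\|_p\le\kappa_p\|f\|_p,\qquad\big\|(|f|^2+|Tf|^2)^{1/2}\big\|_p\le K_p\|f\|_p .$$

Theorem 3 also contains the norm bound for the Beurling–Ahlfors transform proved in [1], and the version for differential forms announced there. No priority is claimed for those cases. The proof in [1] uses the determinant and a projection onto scalar functions with constrained gradient. The proof below needs only the bound on the symbol.

### Sources of the method

We combine two existing ideas. The first is the obstacle decomposition that Ouyang, Spector and Stockdale [19] used for weak-type estimates. We need it for vector-valued functions; for other vector-valued uses see [21] and its references. The second is the Burkholder–Šverák function, which is also central in [1], together with its integral relation to Burkholder's function [2, 6].

The martingale analogue of $K_p$ was studied by Boros, Janakiraman and Volberg [3] and by Ivanisvili [14]. The lower bounds use rank-one convexity, as in [4, 7]. Theorem 2 uses an inequality of Maz'ya [17].

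## 2. Proof of Theorem 3

In this section, integrals without a specified domain are over $\mathbb R^N$.

### 2.1. An obstacle decomposition

**Lemma 4.** *Let $f\in L^2(\mathbb R^N;V)$ and $\lambda,\varepsilon>0$. There are $u\in H^2(\mathbb R^N;V)$ and $\mu\in L^2(\mathbb R^N;V)$ such that $E=\{u\ne0\}$ has finite measure and*
$$f=\mu+(\varepsilon-\Delta)u,\qquad|\mu|\le\lambda\ \text{ a.e.},\qquad\lambda|E|\le\int_E|f|.$$

*Proof.* For $\delta>0$ and $z\in V$ let
$$j_\delta(z)=\sqrt{|z|^2+\delta^2}-\delta,\qquad\beta_\delta(z)=\nabla j_\delta(z)=\frac z{\sqrt{|z|^2+\delta^2}}.$$
The function $j_\delta$ is convex, $\beta_\delta$ is smooth and Lipschitz, and $\beta_\delta(0)=0$. Hence every $v\in H^2(\mathbb R^N;V)$ satisfies $\beta_\delta(v)\in H^1$ and
$$\int(\varepsilon-\Delta)v\cdot\beta_\delta(v)=\int\Big(\varepsilon\,v\cdot\beta_\delta(v)+\sum_j\partial_jv\cdot D\beta_\delta(v)\,\partial_jv\Big)\ge0.\tag{2.1}$$

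The functional
$$v\mapsto\int\Big(\tfrac12|\nabla v|^2+\tfrac\varepsilon2|v|^2+\lambda j_\delta(v)-f\cdot v\Big)$$
is continuous, convex and coercive on $H^1$. Its minimizer $u_\delta$ solves
$$(\varepsilon-\Delta)u_\delta+\mu_\delta=f,\qquad\mu_\delta:=\lambda\beta_\delta(u_\delta)\in L^2 ,$$
so $u_\delta\in H^2$. By (2.1), $\int(f-\mu_\delta)\cdot\mu_\delta\ge0$, and therefore $\|\mu_\delta\|_2\le\|f\|_2$. The equation now bounds $u_\delta$ in $H^2$, uniformly in $\delta$.

Along a sequence $\delta\to0$ we have $\mu_\delta\rightharpoonup\mu$ in $L^2$ and $u_\delta\rightharpoonup u$ in $H^2$. By Rellich's theorem we may also assume $u_\delta\to u$ a.e. The equation and the bound $|\mu_\delta|\le\lambda$ pass to the limit.

On $E$ we have $\mu_\delta\to\lambda u/|u|$ a.e., so $\mu=\lambda u/|u|$ there. Since $\mu\in L^2$, it follows that $|E|<\infty$.

Finally, (2.1) with $v=u$ gives $\int_E(f-\mu)\cdot\beta_\delta(u)\ge0$. Letting $\delta\to0$, dominated convergence yields
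$$\lambda|E|\le\int_Ef\cdot\frac u{|u|}\le\int_E|f|.\qquad\square$$

### 2.2. An integral inequality for Burkholder's function

For $a,b\ge0$ and $\lambda>0$, the Burkholder–Šverák function is
$$L_\lambda(a,b)=\begin{cases}a^2-b^2,&a+b\le\lambda,\\2\lambda a-\lambda^2,&a+b>\lambda.\end{cases}$$
It is continuous, and
$$|L_\lambda(a,b)|\le2\min\{(a+b)^2,\ \lambda(a+b)\}.\tag{2.2}$$
The identity $(a^2-b^2)-(2\lambda a-\lambda^2)=(\lambda-a)^2-b^2$ shows that
$$L_\lambda(a,b)\ge2\lambda a-\lambda^2\ \text{ for all }a,b,\qquad L_\lambda(a,b)\ge a^2-b^2\ \text{ if }a\le\lambda.\tag{2.3}$$

**Lemma 5.** *For $f\in L^2(\mathbb R^N;V)$ and $\lambda>0$ we have $\int L_\lambda(|f|,|Tf|)\ge0$.*

*Proof.* Let $T_\varepsilon$ have symbol $m(\xi)/(\varepsilon+|\xi|^2)$. By Plancherel's theorem it is a contraction on $L^2$. Put $g=T_\varepsilon f$ and take $u,\mu,E$ from Lemma 4. Then
$$g=T_\varepsilon\mu-\sum_{j,k}M_{jk}\partial_j\partial_ku .$$

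The gradient of a Sobolev function vanishes a.e. on its zero set. Applying this to $u$ and then to $\nabla u$ gives $\nabla^2u=0$ a.e. on $E^c$. Thus $f=\mu$ and $g=T_\varepsilon\mu$ a.e. on $E^c$. In particular $|f|\le\lambda$ a.e. on $E^c$, and
$$\int_{E^c}|g|^2\le\|\mu\|_2^2\le\int_{E^c}|f|^2+\lambda^2|E|.$$
Use the first inequality of (2.3) on $E$ and the second on $E^c$:
$$\int L_\lambda(|f|,|g|)\ge\int_E(2\lambda|f|-\lambda^2)+\int_{E^c}(|f|^2-|g|^2)\ge2\lambda\Big(\int_E|f|-\lambda|E|\Big)\ge0 .$$
As $\varepsilon\to0$, $T_\varepsilon f\to Tf$ in $L^2$. Since $L_\lambda$ is continuous and satisfies (2.2), the inequality passes to the limit. $\square$

Let $1<p<2$ and define
$$B(a,b)=\big((p-1)b-a\big)(a+b)^{p-1}.$$
With $s=a+b$, splitting the integral at $\lambda=s$ gives
$$\int_0^\infty\lambda^{p-3}L_\lambda(a,b)\,d\lambda=\frac{2as^{p-1}}{p-1}-\frac{s^p}p+\frac{(a-b)s^{p-1}}{2-p}=-\frac{2\,B(a,b)}{p(p-1)(2-p)}.$$
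By (2.2), the integral of the absolute value is at most a constant times $s^p$.

The Mikhlin theorem shows that $T$ is bounded on $L^p$ with some constant. So Fubini's theorem applies for $f\in L^2\cap L^p$, and Lemma 5 gives
$$\int B(|f|,|Tf|)\le0.\tag{2.4}$$

### 2.3. Two pointwise bounds

Here and in Section 4 we write
$$t_0=1-\frac1p,\qquad w(t)=p-1-pt .$$
The first inequality of the next lemma is Burkholder's [6].

**Lemma 6.** *For $1<p<2$ there are $c_1,c_2>0$ such that, for all $a,b\ge0$,*
$$b^p-\kappa_p^pa^p\le c_1B(a,b),\qquad(a^2+b^2)^{p/2}-K_p^pa^p\le c_2B(a,b).$$

*Proof.* By homogeneity take $(a,b)=(t,1-t)$ with $0\le t\le1$. Then $B(a,b)=w(t)$.

*First inequality.* Let $h(t)=(1-t)^p-\kappa_p^pt^p$. Since $1-t_0=\kappa_pt_0$ and $\kappa_p>1$, we have $h(t_0)=0$ and $h''(t_0)<0$. The tangent line to $h$ at $t_0$ is $c_1w$, where $c_1=\kappa_pp^{2-p}$.

The function $h''$ is increasing. So $h$ is concave on an initial interval containing $t_0$ and convex afterwards. It therefore suffices to check $h(1)\le c_1w(1)$, which reads $p^{2-p}(p-1)^{p-1}\le1$. The weighted arithmetic–geometric mean inequality gives
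$$p^{2-p}(p-1)^{p-1}\le(2-p)p+(p-1)^2=1 .$$

*Second inequality.* Now let $h(t)=(t^2+(1-t)^2)^{p/2}-K_p^pt^p$, a function in $C^1[0,1]$. For $0<t\le1$,
$$h''(t)=pt^{p-2}\Big[\varphi\Big(\frac{1-t}t\Big)-(p-1)K_p^p\Big],\qquad\varphi(z)=(1+z^2)^{\frac p2-2}\big(p(1+z^2)+2(2-p)z\big).$$
Moreover,
$$\varphi'(z)=(2-p)(1+z^2)^{\frac p2-3}\big(2-pz-2(3-p)z^2-pz^3\big).$$
The last factor is decreasing on $[0,\infty)$, so $\varphi$ first increases and then decreases. Hence $J=\{t\in(0,1]:h''(t)>0\}$ is an interval, possibly empty.

By (1.1), $h\le(K_p^p-1)w$ on $[0,t_0]$. Since $h(0)=1$,
$$c_2:=\sup_{0\le t<t_0}\frac{h(t)}{w(t)}\in(0,K_p^p-1].$$
Put $d=c_2w-h$. Then
$$d\ge0\text{ on }[0,t_0],\qquad d(1)=K_p^p-1-c_2\ge0,\qquad d'(1)=p\,d(1).$$

There is a point $t_1\in[0,t_0]$ with $d(t_1)=0$ and $d'(t_1)\ge0$. If the supremum defining $c_2$ is attained, take a point where it is attained. Otherwise $d/w\to0$ along a sequence tending to $t_0$, which gives $d(t_0)=d'(t_0)=0$.

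Suppose that $d$ has a negative minimum, necessarily at some $t_2\in(t_0,1)$. Then $d''(t_2)\ge0$, so $t_2\notin J$. Since $d(t_2)<0$, the function $d$ is not convex on $[t_1,t_2]$, so $J$ meets $(t_1,t_2)$. As $J$ is an interval, it lies to the left of $t_2$. Thus $d$ is convex on $[t_2,1]$, and
$$d(t_2)\ge d(1)-(1-t_2)d'(1)=\big(1-p(1-t_2)\big)d(1)\ge0 .$$
This is a contradiction, so $d\ge0$ on $[0,1]$. $\square$

### 2.4. Conclusion

For $1<p<2$, Theorem 3 follows from (2.4), Lemma 6 and density. For $p=2$ it follows from Plancherel's theorem.

Let $p>2$. The adjoint of $T$ has symbol $m(\xi)^{\mathsf T}/|\xi|^2$ and satisfies the same hypothesis. Duality gives $\|Tf\|_p\le(p-1)\|f\|_p$. The triangle inequality in $L^{p/2}$ then gives
$$\big\||f|^2+|Tf|^2\big\|_{p/2}\le\|f\|_p^2+\|Tf\|_p^2\le K_p^2\|f\|_p^2.\qquad\square$$

## 3. Proof of Theorem 1(a)

Extend $P$ by zero to $\mathbb R^N$ and write
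$$S=\operatorname{dev}\operatorname{sym}P,\qquad A=\operatorname{skew}P,\qquad\tau=\operatorname{tr}P,\qquad F=\operatorname{Curl}P .$$
Let $V$ be the space of symmetric trace-free matrices and $W$ its orthogonal complement. Then $P-S=A+\frac\tau NI$ takes values in $W$.

**Step 1: a differential identity.** The definition of $F$ gives
$$\partial_lA_{jk}=\partial_k(\operatorname{sym}P)_{jl}-\partial_j(\operatorname{sym}P)_{kl}+\tfrac12(F_{jlk}-F_{klj}+F_{ljk}),$$
$$\partial_l\tau=\sum_i\partial_iP_{il}+\sum_iF_{ili}.$$
Apply $\partial_l$ to both identities and sum over $l$. In the first, the trace part of $\operatorname{sym}P$ cancels. In the second, use $\sum_{i,l}\partial_i\partial_lP_{il}=\sum_{i,l}\partial_i\partial_lS_{il}+\frac1N\Delta\tau$. We obtain
$$\Delta(P-S)=m(\partial)S+\ell(\partial)F,\tag{3.1}$$
where
$$m(\xi)S=S\xi\otimes\xi-\xi\otimes S\xi+\frac{\xi\cdot S\xi}{N-1}\,I,$$
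$$(\ell(\xi)F)_{jk}=\frac12\sum_l\xi_l(F_{jlk}-F_{klj}+F_{ljk})+\frac{\delta_{jk}}{N-1}\sum_{i,l}\xi_lF_{ili}.$$
Note that $m(\xi)$ maps $V$ into $W$.

**Step 2: bounds for the symbols.** For $S\in V$ and any tensor $F$ that is skew in its last two indices, we claim
$$|m(\xi)S|\le|\xi|^2|S|,\qquad|\ell(\xi)F|\le\sqrt2\,|\xi||F|.\tag{3.2}$$
By homogeneity and invariance under orthogonal changes of basis, take $\xi=e_1$.

Since $S$ is trace-free, $\sum_{k\ge2}S_{kk}^2\ge S_{11}^2/(N-1)$. Hence
$$|m(e_1)S|^2=2\sum_{k\ge2}S_{1k}^2+\frac N{(N-1)^2}S_{11}^2\le2\sum_{k\ge2}S_{1k}^2+\frac N{N-1}S_{11}^2\le|S|^2 .$$

For the second bound, the Cauchy–Schwarz inequality gives
$$\begin{aligned}|\ell(e_1)F|^2&=2\sum_{k\ge2}F_{11k}^2+\frac12\sum_{2\le j<k}(F_{j1k}-F_{k1j}+F_{1jk})^2+\frac N{(N-1)^2}\Big(\sum_{i\ge2}F_{i1i}\Big)^2\\&\le2\sum_{k\ge2}F_{11k}^2+\frac32\sum_{2\le j<k}(F_{j1k}^2+F_{k1j}^2+F_{1jk}^2)+\frac N{N-1}\sum_{i\ge2}F_{i1i}^2 .\end{aligned}$$
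The squares in the last line are distinct terms of $|F|^2$, and every coefficient is at most $2$. This proves (3.2).

**Step 3: the leading term.** Let $\Gamma$ be the fundamental solution of $\Delta$, so that $\nabla\Gamma(x)=x/(N\omega_N|x|^N)$. Convolving (3.1) with $\Gamma$ gives
$$P=S+TS+Q,\qquad Q(x)=\frac1{N\omega_N}\int_\Omega\frac{\ell(x-y)F(y)}{|x-y|^N}\,dy,$$
where $T$ has symbol $m(\xi)/|\xi|^2$. Since $TS$ takes values in $W$, we have $|S+TS|^2=|S|^2+|TS|^2$ pointwise. Theorem 3 and (3.2) now yield
$$\|P-S\|_p\le\kappa_p\|S\|_p+\|Q\|_{L^p(\Omega)},\qquad\|P\|_p\le K_p\|S\|_p+\|Q\|_{L^p(\Omega)}.$$

**Step 4: the remainder.** It remains to show $\|Q\|_{L^p(\Omega)}\le C|\Omega|^\sigma\|F\|_r$. By (3.2),
$$|Q|\le\sqrt2\,\gamma*|F|,\qquad\gamma(x)=\frac1{N\omega_N|x|^{N-1}}.$$
If $|\Omega|<\infty$ and $1\le q<\frac N{N-1}$, then, because $\gamma$ is radially decreasing,
$$\sup_x\|\gamma(x-\cdot)\|_{L^q(\Omega)}\le\|\gamma\|_{L^q(B_{R_\Omega})}=c_{N,q}\,R_\Omega^{\frac Nq-N+1},\qquad c_{N,1}=1.\tag{3.3}$$

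- If $r=p$, Schur's test and (3.3) with $q=1$ give $\|Q\|_{L^p(\Omega)}\le\sqrt2\,R_\Omega\|F\|_p$.
- If $r>p$, combine this with Hölder's inequality.
- If $r<p$ and $\sigma>0$, use Young's inequality for integral operators and (3.3) with $\frac1q=1+\frac1p-\frac1r$. Then $\frac Nq-N+1=N\sigma$.
- If $\sigma=0$ and $r>1$, use the Hardy–Littlewood–Sobolev inequality.

The last case is $r=1$, $p=\frac N{N-1}$, $N\ge3$. We use the Bourgain–Brezis inequality [5, 20]: if $X,\psi\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ and $\operatorname{div}X=0$, then
$$\Big|\int X\cdot\psi\Big|\le C_N\|X\|_1\|\nabla\psi\|_N .$$
By duality and the Calderón–Zygmund estimate, it gives $\|\partial_n\Gamma*X\|_{N/(N-1)}\le C_N'\|X\|_1$ for each $n$.

For any $i$ and distinct $j,k,l$, the field
$$X=F_{ikl}e_j+F_{ilj}e_k+F_{ijk}e_l$$
is divergence-free. Since $N\ge3$, every component $F_{ijk}$ with $j\ne k$ occurs in such a field. The entries of $Q$ are linear combinations of the functions $\partial_n\Gamma*F_{ijk}$, so $\|Q\|_{N/(N-1)}\le C\|F\|_1$. $\square$

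## 4. Proof of Theorem 1(b)

The lower bounds already hold for gradients, on which the curl term vanishes.

**Lemma 7.** *Let $1<p<\infty$, and let $\Phi:[0,\infty)^2\to\mathbb R$ be continuous and positively $p$-homogeneous. Suppose that*
$$\int_\Omega\Phi(|\operatorname{sym}\nabla u|,|\operatorname{skew}\nabla u|)\ge0\qquad\text{for all }u\in C_c^\infty(\Omega;\mathbb R^N).$$
*Then, for $0\le t\le t_0$,*
$$\Phi(t,1-t)+w(t)\Phi(1,0)\ge0,\qquad\Phi(1-t,t)+w(t)\Phi(0,1)\ge0.\tag{4.1}$$

*Proof.* Put $G(X)=\Phi(|\operatorname{sym}X|,|\operatorname{skew}X|)$. Fix a ball $D\subset\Omega$ and let
$$G^{qc}(X)=\inf_{u\in C_c^\infty(D;\mathbb R^N)}\frac1{|D|}\int_DG(X+\nabla u).$$
For continuous $G$, this envelope is either identically $-\infty$, or finite and quasiconvex, and hence convex along rank-one lines. See [9, Theorem 6.9] and [15, Appendix]. By hypothesis $G^{qc}(0)=0$, so the second alternative holds. Also $G^{qc}\le G$, and $G^{qc}$ is positively $p$-homogeneous.

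Define
$$M(x,y)=\frac{(x+y)\,e_1\otimes e_2+(x-y)\,e_2\otimes e_1}{\sqrt2},\qquad U(x,y)=\frac14\sum_{\pm,\pm}G^{qc}\big(M(\pm x,\pm y)\big).$$
We have $|\operatorname{sym}M(x,y)|=|x|$ and $|\operatorname{skew}M(x,y)|=|y|$, and the matrices $M(1,\pm1)$ have rank one. Thus $U$ is even in each variable, positively $p$-homogeneous, and convex in the directions $(1,\pm1)$. Moreover $U(x,y)\le\Phi(|x|,|y|)$.

The function $v(t)=U(t,1-t)$ is convex on $\mathbb R$. For $t>1$, evenness and homogeneity give
$$v(t)=(2t-1)^p\,v\Big(\frac t{2t-1}\Big).$$
So the one-sided derivatives satisfy $v'_+(1)=2p\,v(1)-v'_-(1)$. Since $v'_-(1)\le v'_+(1)$, we get $v'_-(1)\le p\,v(1)$.

For $0\le t\le t_0$ we have $w(t)\ge0$, and therefore
$$\Phi(t,1-t)\ge v(t)\ge v(1)-(1-t)v'_-(1)\ge-w(t)v(1)\ge-w(t)\Phi(1,0).$$
The same argument applied to $U(y,x)$ gives the second inequality. $\square$

Take $\Phi(a,b)=k^pa^p-b^p$ and $t=t_0$. The two inequalities (4.1) give $k\ge1/(p-1)$ and $k\ge p-1$. Hence $k\ge\kappa_p$.

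Next take $\Phi(a,b)=K^pa^p-(a^2+b^2)^{p/2}$. The second inequality at $t=t_0$ gives $K\ge\sqrt{1+(p-1)^2}$, which settles $p\ge2$. The first gives
$$K^p\big(t^p+w(t)\big)\ge\big(t^2+(1-t)^2\big)^{p/2}+w(t)\qquad(0\le t\le t_0).$$
By (1.1), this is $K\ge K_p$ for $1<p<2$. $\square$

**Remark.** At $t=t_0$ the quotient in (1.1) equals $(1+\kappa_p^2)^{p/2}$, but this is not always its maximum. Its derivative at $t_0$ has the sign of
$$1+\kappa_p^2-(1+\kappa_p^2)^{1-p/2}-\kappa_p(1+\kappa_p)^{2-p}=\big(1-\tfrac32\log2\big)(2-p)+O\big((2-p)^2\big).$$
Since $\frac32\log2>1$, we have $K_p>\sqrt{1+\kappa_p^2}$ for $p<2$ close to $2$. Compare the martingale result of [14].

## 5. Proof of Theorem 2

Identify $F=\operatorname{Curl}P$ with the vector field $F_i=\partial_1P_{i2}-\partial_2P_{i1}$, and use the unitary Fourier transform. For $\xi\ne0$ let $n=\xi/|\xi|$ and $n^\perp=(-n_2,n_1)$. In the basis $(n,n^\perp)$ write
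$$\widehat P=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
Then $\widehat F=i|\xi|\widehat Pn^\perp=i|\xi|(b\,n+d\,n^\perp)$, and
$$\|\operatorname{sym}P\|_2^2=\|a\|_2^2+\|d\|_2^2+\tfrac12\|b+c\|_2^2,\qquad\|\operatorname{skew}P\|_2^2=\tfrac12\|b-c\|_2^2 .$$

**Step 1: Maz'ya's inequality.** We claim that
$$\big|\,\|b\|_2^2-\|d\|_2^2\,\big|\le\frac1{4\pi}\|F\|_1^2.\tag{5.1}$$
This is the planar case of an inequality from [17]; here is a short proof. We have
$$|b|^2-|d|^2=|\xi|^{-4}\,\overline{\widehat F}\cdot\big(2\xi\otimes\xi-|\xi|^2I\big)\widehat F .$$
Insert $|\xi|^{-4}=\int_0^\infty te^{-t|\xi|^2}dt$. Fubini's theorem applies because $\widehat F/|\xi|\in L^2$. With the heat kernel $g_t(x)=(4\pi t)^{-1}e^{-|x|^2/(4t)}$, Plancherel's theorem gives
$$\|b\|_2^2-\|d\|_2^2=-\int_0^\infty t\iint F(x)\cdot H_t(x-y)F(y)\,dx\,dy\,dt,$$
where
$$H_t(x)=2\nabla^2g_t(x)-\Delta g_t(x)\,I=\frac{2x\otimes x-|x|^2I}{4t^2}\,g_t(x).$$
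The operator norm of $H_t(x)$ is $|x|^2g_t(x)/(4t^2)$. For $x\ne0$,
$$\int_0^\infty t\,\frac{|x|^2g_t(x)}{4t^2}\,dt=\frac{|x|^2}{16\pi}\int_0^\infty e^{-|x|^2/(4t)}\,\frac{dt}{t^2}=\frac1{4\pi}.$$
This proves (5.1).

**Step 2: the estimates.** Write $b-c=2b-(b+c)$. By (5.1),
$$\|\operatorname{skew}P\|_2\le\frac{\|b+c\|_2}{\sqrt2}+\sqrt2\,\|b\|_2\le\frac{\|b+c\|_2}{\sqrt2}+\sqrt2\,\|d\|_2+\frac{\|F\|_1}{\sqrt{2\pi}}.$$
By Cauchy–Schwarz, the first two terms on the right sum to at most $\sqrt3\,\|\operatorname{sym}P\|_2$. This is (1.4). Inequality (1.5) follows from (1.4), the identity $\|P\|_2^2=\|\operatorname{sym}P\|_2^2+\|\operatorname{skew}P\|_2^2$, and the triangle inequality in $\mathbb R^2$.

**Step 3: optimality of $1/\sqrt{2\pi}$.** The inequalities are invariant under translations and dilations, so we may assume $B_3(0)\subset\Omega$. Take $P=\phi\,(e_1\otimes e_2-e_2\otimes e_1)$. Then $\operatorname{sym}P=0$ and $|F|=|\nabla\phi|$. As $\phi$ runs through mollifications converging to the indicator function of the unit disc,
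$$\|P\|_2=\|\operatorname{skew}P\|_2\to\sqrt{2\pi},\qquad\|F\|_1\to2\pi .$$
So the coefficient of $\|F\|_1$ is at least $1/\sqrt{2\pi}$.

**Step 4: optimality of $\sqrt3$ and $2$.** In polar coordinates $(\rho,\theta)$ put
$$P_0=\frac1\rho\big(e_1\otimes e_\rho+2\sin\theta\;e_\rho\otimes e_\theta\big).$$
Each row of $P_0$ corresponds to a closed form $\alpha\,d\rho/\rho+\eta(\theta)\,d\theta$ with $\alpha$ constant. Hence $\operatorname{Curl}P_0=0$ away from the origin. In the basis $(e_\rho,e_\theta)$,
$$P_0=\frac1\rho\begin{pmatrix}\cos\theta&2\sin\theta\\-\sin\theta&0\end{pmatrix},$$
so
$$|\operatorname{sym}P_0|^2=\frac{\cos^2\theta+\frac12\sin^2\theta}{\rho^2},\qquad|\operatorname{skew}P_0|^2=\frac{9\sin^2\theta}{2\rho^2}.$$

Let $\chi_\varepsilon(\rho)$ be smooth, equal to $1$ on $[2\varepsilon,1]$, zero outside $[\varepsilon,2]$, and monotone on the two remaining intervals. Put $P_\varepsilon=\chi_\varepsilon P_0$. Then $|\operatorname{Curl}P_\varepsilon|\le2|\chi_\varepsilon'|/\rho$, so $\|\operatorname{Curl}P_\varepsilon\|_1\le8\pi$. On the other hand,
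$$\|\operatorname{sym}P_\varepsilon\|_2^2=\frac{3\pi}2\log\frac1\varepsilon+O(1),\qquad\|\operatorname{skew}P_\varepsilon\|_2^2=\frac{9\pi}2\log\frac1\varepsilon+O(1).$$
As $\varepsilon\to0$, the curl term becomes negligible, and
$$\frac{\|\operatorname{skew}P_\varepsilon\|_2}{\|\operatorname{sym}P_\varepsilon\|_2}\to\sqrt3,\qquad\frac{\|P_\varepsilon\|_2}{\|\operatorname{sym}P_\varepsilon\|_2}\to2 .\qquad\square$$
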